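\documentclass[a4paper,12pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{enumitem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CDD}{\overline{\DD}}
\newcommand{\CBB}{\overline{\BB}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}

\newtheorem{THE}{Theorem}[section]
\newtheorem{PROP}[THE]{Proposition}
\newtheorem{LEM}[THE]{Lemma}
\newtheorem{CRL}[THE]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[THE]{Definition}
\newtheorem{RM}[THE]{Remark}
\newtheorem{PROBLEM}[THE]{Problem}

\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\begin{document}

\title{Complete negatively curved manifolds\\exhausted by Stein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
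\maketitle

\begin{abstract}
For every $n\geq 2$ we construct an $n$-dimensional complex manifold which is an increasing union of Stein domains and admits a complete, bounded, injective holomorphic immersion into a Euclidean space, but is not Stein.
Thus the union problem has a negative answer even for complete Kobayashi hyperbolic manifolds.

The universal covering of this manifold is not Stein either.
It carries a complete K\"ahler metric with holomorphic bisectional curvature at most $-1$, and it contains no compact analytic set of positive dimension.
This settles, in the negative, the form of Problem 35 of Yau's 1982 list in which such sets are excluded.
\end{abstract}

\section{Introduction}\label{sect_intro}

Let $X$ be a connected complex manifold of dimension $n\geq 2$ which is the union of an increasing sequence of Stein domains.
The union problem asks whether $X$ is itself a Stein manifold.
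We consider this problem under assumptions of completeness and negative curvature.

The answer is positive when $X$ is a domain in $\CC^n$, by the theorem of Behnke and Stein \cite{behnkestein}, and more generally when it is a domain in a Stein manifold \cite{docquiergrauert}.
The first counterexamples are due to Forn{\ae}ss \cite{fornaess76,fornaess77,fornaess78}.
Later ones include increasing unions of copies of $\CC^2$ (see \cite{wold}, \cite{bocthalerforstneric}) and a recent example of Kusakabe and Ohsawa \cite{kusakabeohsawa}, on which holomorphic functions and vector fields have arbitrary jets at every finite set.
On the other hand, hyperbolicity is known to restore the positive answer in several situations.
Forn{\ae}ss and Sibony \cite{fornaesssibony} proved that a Kobayashi hyperbolic increasing union of balls is a ball; for results of this kind with other model domains see \cite{bbmv} and the references there.

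A related question comes from differential geometry.
By a theorem of Wu (see \cite{greenewu}), a complete simply connected K\"ahler manifold of non-positive sectional curvature is Stein.
Problem 35 of Yau's list \cite{yau} asks whether negative holomorphic bisectional curvature is enough.
Mohsen \cite{mohsen} found compact counterexamples.
Non-compact ones were then obtained by H. Wu and B. Yang, as total spaces of vector bundles over Mohsen's manifolds (see the account in \cite[Section 1.1]{xia}), and in dimension two by Xia \cite{xia}.
All these manifolds fail to be Stein for the same reason: they contain a compact analytic set of positive dimension.
Whether this is the only obstruction is asked, for $n\geq 3$, in the 2026 commentary on Yau's list, and the question is left unanswered in \cite[Section 4]{xia}.
There is a positive result of Griffiths and Shiffman (see \cite[Theorem 8.2]{siu}): a complete K\"ahler manifold of non-positive holomorphic sectional curvature is Stein if it admits a locally biholomorphic map to $\CC^n$.

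In Section \ref{sect_main} we construct, for every $n\geq 2$, an increasing union $X$ of Stein domains which is not Stein, although it admits a complete injective holomorphic immersion into a ball (Theorem \ref{th_main}).
In Section \ref{sect_curv} we deduce that $X$ is complete hyperbolic and has a complete K\"ahler metric with holomorphic bisectional curvature at most $-1$ (Corollary \ref{cor_union}).
In particular, the result of Griffiths and Shiffman does not extend to immersions of positive codimension.
In Section \ref{sect_simply} we show that the universal covering of $X$ is not Stein.
This answers the above question on Yau's problem in the negative, in all dimensions $n\geq 2$ (Theorem \ref{th_yau}).

The manifold $X$ contains analytic discs whose boundaries stay in one compact set $K$ and whose centres tend to infinity.
The idea of adding such discs one at a time, by modifying a Stein surface along a curve, goes back to Forn{\ae}ss.
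Complete bounded complex submanifolds, whose existence was asked about by P. Yang \cite{yang}, were constructed by Jones \cite{jones}, Globevnik \cite{globevnik} and others, and the use of labyrinths to force completeness goes back to Jorge and Xavier \cite{jorgexavier}.
The difficulty in combining the two ideas is that the labyrinths have to be placed inside the holomorphic hull of $K$, so no holomorphic function can be small on $K$ and large on them.
We separate a labyrinth from $K$ by meromorphic functions instead, and we choose them to vanish on a disc which has its boundary in $K$ and winds through the labyrinth.
After the modification which makes these functions holomorphic, the labyrinth can be discarded, while the disc survives and allows the procedure to be repeated.
The disc and the modification are prepared in Section \ref{sect_general}.

To summarise, the following conditions on a connected complex manifold will appear:
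\begin{enumerate}[label=(p\arabic*)]
\item\label{p_kob} It is complete Kobayashi hyperbolic.
\item\label{p_curv} It has a complete K\"ahler metric with holomorphic bisectional curvature at most $-1$.
\item\label{p_imm} It admits a complete holomorphic immersion into a ball.
\item\label{p_inj} It admits a complete injective holomorphic immersion into a ball.
\end{enumerate}
Each of them implies the previous one (see Section \ref{sect_curv}).
We prove that an increasing union of Stein domains need not be Stein if it satisfies \ref{p_inj}, nor if it is simply connected and satisfies \ref{p_imm}.

\section{Preliminaries}\label{sect_prelim}

We write $\DD$ for the open unit disc, $\TT$ for the unit circle and $\BB_N$ for the open unit ball of the Euclidean norm $\|\cdot\|$ in $\CC^N$.
Manifolds are second countable, but not necessarily connected; domains are connected.
A \textit{surface} is a complex manifold of dimension two, and a \textit{curve} in it is a closed analytic subset of pure dimension one.

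A map defined on a compact set is called holomorphic if it extends holomorphically to a neighbourhood of that set.
An \textit{analytic disc} in $X$ is a holomorphic map $\CDD\to X$.

A \textit{path} is a continuous map of an interval, and the length of a path in $\CC^N$ is its total variation.
If $F:X\to\CC^N$ is continuous and $\sigma$ is a path in $X$, then the length of $F\circ\sigma$ is called the $F$\textit{-length} of $\sigma$.

\begin{DEF}\label{def_complete}
A holomorphic immersion $F:X\to\CC^N$ is \textit{complete} if every path $\sigma:[0,1)\to X$ of finite $F$-length has relatively compact image.
\end{DEF}

Equivalently, the pull-back of the Euclidean metric is complete on every component of $X$.
In this case, by the Hopf--Rinow theorem, the points which can be joined to a given compact set by a path of $F$-length at most $1$ form a compact set.

We shall use the following theorem of Alarc\'on, Globevnik and L\'opez \cite{agl}.

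\begin{THE}\label{th_agl}
There exists a complete proper holomorphic embedding $J:\DD\to\BB_2$.
\end{THE}

\noindent
We fix such a map $J$ for the whole paper.
Automorphisms of $\BB_2$ are bi-Lipschitz, so we may assume that $J(0)=0$ and that both coordinates of $J'(0)$ are non-zero.

We also need some standard facts on Stein manifolds (see \cite{hormander}, \cite{forstneric}).
If $S$ is Stein, then so are its closed complex submanifolds, the complement of a closed complex hypersurface in $S$, the preimage of a ball or a polydisc under a holomorphic map $S\to\CC^N$, and the total space of a holomorphic line bundle over $S$.
So is every covering space of $S$ \cite{stein}.
Every compact subset of $S$ has a relatively compact Stein neighbourhood.
Cartan's Theorem A and Remmert's proper mapping theorem will be used freely.
The next statement combines Theorems 5.3.6 and 5.3.9 of \cite{hormander}.

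\begin{THE}\label{th_embedding}
Let $S$ be a Stein surface.
Then $S$ admits a proper holomorphic embedding into $\CC^5$, and every holomorphic map $S\to\CC^5$ is a locally uniform limit of injective holomorphic immersions.
\end{THE}

We close this section with two elementary lemmas, which make our estimates stable under small perturbations.

\begin{LEM}\label{lem_paths}
Let $Q,A,B\subset\CC^N$ be compact and let $M>0$.
Suppose that every path in $Q$ from $A$ to $B$ has length greater than $M$.
Then for some $\delta>0$ the same is true with $Q$, $A$, $B$ replaced by their $\delta$-neighbourhoods.
\end{LEM}

\begin{proof}
Otherwise for $\delta=1,\frac12,\frac13,\ldots$ there are such paths of length at most $M$.
Parametrise them by $M$-Lipschitz maps of $[0,1]$.
By the Arzel\`a--Ascoli theorem a subsequence converges to an $M$-Lipschitz path in $Q$ from $A$ to $B$, a contradiction.
\end{proof}

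\begin{LEM}\label{lem_lipschitz}
Let $G:S\to\CC^N$ be an injective holomorphic immersion of a complex manifold, let $L\subset S$ be compact and let $L_1$ be a compact neighbourhood of $L$.
Then there is a constant $c$ such that every holomorphic map $f$ from $L_1$ to a Euclidean space satisfies
$$\|f(x)-f(y)\|\leq c\,\|G(x)-G(y)\|\,\max_{L_1}\|f\|,\qquad x,y\in L.$$
\end{LEM}

\begin{proof}
Near each point, some of the components of $G$ form a coordinate system.
Hence the Cauchy estimates give the inequality in a neighbourhood of the diagonal of $L\times L$.
Outside this neighbourhood $\|G(x)-G(y)\|$ has a positive lower bound.
\end{proof}

\section{General constructions}\label{sect_general}

The first aim of this section is to find a disc which is close to a horizontal line in $\CC^2$ and reaches the origin through a labyrinth.
We use a well-known way of pushing the boundary of an analytic disc along a family of linear discs (compare \cite{forstnericglobevnik}).
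A holomorphic map $f$ from a closed disc centred at $0$ to $\CC^2$ will be called \textit{centred} if $f^{-1}(0)=\{0\}$ and $f'(0)\neq 0$.

\begin{LEM}\label{lem_push}
Let $f:\CDD\to\CC^2$ be centred, let $v:\TT\to\CC^2$ be continuous, and let $R>1$, $\eta>0$.
Put
$$\Sigma_t:=\{f(\xi)+\lambda v(\xi):\xi\in\TT,\ |\lambda|=t\},\qquad \Sigma:=\bigcup_{0\leq t\leq R}\Sigma_t,$$
and suppose that $0\notin\Sigma$.
Then there are $r>1$ and a centred map $g:r\CDD\to\CC^2$ with $g'(0)=f'(0)$, such that the sets $g(r\CDD)$, $g(\TT)$, $g(r\TT)$ lie in the $\eta$-neighbourhoods of $f(\CDD)\cup\Sigma$, $\Sigma_1$, $\Sigma_R$, respectively.
\end{LEM}

\begin{proof}
We may assume that $\eta<\dist(0,\Sigma)$.
Take a $\CC^2$-valued Laurent polynomial $u$ with $R\|u-v\|<\eta$ on $\TT$.
There is $\kappa\in(0,1)$ such that $f$ is holomorphic on $(1+\kappa)\CDD$ and
$$\|f(\zeta)-f(\xi)\|+R\|u(\zeta)-v(\xi)\|<\eta\quad\text{for }\ 1-\kappa\leq|\zeta|\leq1+\kappa,\ \ \xi=\zeta/|\zeta|.$$
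For a large integer $d$ put $g(\zeta):=f(\zeta)+\zeta^du(\zeta)$ and $r:=R^{1/d}$.
Then $r<1+\kappa$, the map $g$ is holomorphic on $r\CDD$, and $g'(0)=f'(0)$.
If $1-\kappa\leq|\zeta|\leq r$, then $g(\zeta)$ is at distance less than $\eta$ from the point $f(\xi)+\zeta^dv(\xi)\in\Sigma_{|\zeta|^d}$; in particular $g(\zeta)\neq0$.
On $(1-\kappa)\CDD$ the maps $g(\zeta)/\zeta$ converge uniformly, as $d\to\infty$, to the nowhere vanishing map $f(\zeta)/\zeta$.
So all the requirements are met for large $d$.
\end{proof}

\begin{PROP}\label{prop_disc}
Let $R>2$, $\eps\in(0,1)$ and $M>0$.
Then there are a compact set $\Lambda\subset\eps\BB_2$, a number $r>1$ and a centred map $\gamma=(\gamma_1,\gamma_2):r\CDD\to\CC^2\setminus\Lambda$ such that:
\begin{enumerate}
\item\label{d_long} Every path in $\CC^2\setminus\Lambda$ from $0$ to $\partial(\eps\BB_2)$ has length greater than $M$.
\item\label{d_flat} $|\gamma_2|<\eps$ on $r\CDD$, $\ \big||\gamma_1|-1\big|<\eps$ on $\TT$, and $|\gamma_1|>R$ on $r\TT$.
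\item\label{d_smooth} The set $\Gamma:=\gamma(r\DD)\cap(R\DD\times\CC)$ is a curve in $R\DD\times\CC$ without singular points on $\{0\}\times\CC$.
\end{enumerate}
\end{PROP}

\begin{proof}
Put $\tau:=\eps/(4R)$ and $a:=\tau\eps/16$.
We first define the labyrinth $\Lambda$.
Let $Z:=aJ(\DD)$, a curve in $a\BB_2$.
Since $J$ is a complete embedding, there is $b\in(0,a)$ such that every path in $Z$ from $0$ to $\partial(b\BB_2)$ has length greater than $M$.
Let $\delta$ be given by Lemma \ref{lem_paths} for $Q:=Z\cap b\CBB_2$, $A:=\{0\}$ and $B:=\partial(b\BB_2)$, and set
$$\Lambda:=\{x\in b\CBB_2:\dist(x,Q)\geq\delta\}.$$
We may assume that $\delta<b$.
The set $\Lambda$ is compact and disjoint from $Z$.
Stopping a path when it first meets $B$, we see that
\begin{equation}\label{eq_labyrinth}
\text{every path in $\CC^2\setminus\Lambda$ from $\delta\BB_2$ to $\CC^2\setminus b\BB_2$ has length greater than $M$.}
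\end{equation}

Next we push a large piece of $Z$ away from the origin.
As $J$ is proper, for $\varrho<1$ close to $1$ the centred disc $h(\zeta):=aJ(\varrho\zeta)$ satisfies $\|h\|>b$ on $\TT$.
On $\TT$ define $v:=\frac{\eps}{4}(-\overline{h_2},\overline{h_1})/\|h\|$.
Then
$$\|h+\lambda v\|^2=\|h\|^2+\frac{\eps^2|\lambda|^2}{16}>b^2\quad\text{on }\TT,\text{ for every }\lambda\in\CC.$$
Apply Lemma \ref{lem_push} with a small $\eta$ and restrict the resulting map to $\CDD$.
We get a centred disc $f:\CDD\to\CC^2\setminus\Lambda$ with $\eps/8<\|f\|<\eps/3$ on $\TT$.
By the maximum principle $\|f\|<\eps/3$ on $\CDD$.
Both coordinates of $f'(0)=a\varrho J'(0)$ are non-zero, so after a slight rescaling of the variable we may also assume that $f_1f_2\neq 0$ on $\TT$.

Now we push along almost horizontal lines.
On $\TT$ put
$$c:=-\tau\,\frac{f_2\,|f_1|}{f_1\,|f_2|}.$$
If $\xi\in\TT$ and $(z,w)=f(\xi)+\lambda(1,c(\xi))$, then
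$$2\|(z,w)\|\geq|w-c(\xi)z|=|f_2(\xi)-c(\xi)f_1(\xi)|=|f_2(\xi)|+\tau|f_1(\xi)|>\frac{\tau\eps}{8}=2a.$$
So these lines miss $\Lambda\cup\{0\}$.
Moreover $\big||z|-|\lambda|\big|<\eps/3$, and $|w|<5\eps/6$ whenever $|\lambda|\leq 2R$.
Hence Lemma \ref{lem_push}, applied to $f$ and $(1,c)$ with $2R$ in place of $R$ and with a small $\eta$, gives a centred map $\gamma:r\CDD\to\CC^2\setminus\Lambda$ satisfying \ref{d_flat}.

It remains to arrange \ref{d_smooth}.
By \ref{d_flat}, $\gamma$ maps $\{\zeta\in r\DD:|\gamma_1(\zeta)|<R\}$ properly into $R\DD\times\CC$, so $\Gamma$ is a curve.
Its singular set is countable and $\gamma_1$ is not constant.
Therefore there are arbitrarily small $\zeta_0$ for which the line $\{\gamma_1(\zeta_0)\}\times\CC$ contains no singular point of $\Gamma$.
Replace $\gamma$ by $\gamma(\,\cdot+\zeta_0)-\gamma(\zeta_0)$ and $\Lambda$ by $\Lambda-\gamma(\zeta_0)$.
For small $\zeta_0$ the new map is centred, because the old one is injective near $0$ and bounded away from the origin elsewhere.
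The conditions $\Lambda\subset\eps\BB_2$, $\gamma(r\CDD)\cap\Lambda=\varnothing$ and \ref{d_flat} persist, \ref{d_smooth} now holds, and \ref{d_long} follows from \eqref{eq_labyrinth}.
\end{proof}

The second construction removes a compact set $\Lambda$ from a Stein surface while keeping a compact set $L$ and a curve $C$.
It is an affine modification in the sense of \cite{kalimanzaidenberg}.
Note that $\Lambda$ is allowed to lie in the holomorphic hull of $L$.
Inequalities between the norms of two sections of one line bundle do not depend on the choice of a Hermitian metric.

\begin{LEM}\label{lem_modification}
Let $C$ and $D$ be curves in a Stein surface $V$, with $C$ smooth at every point of $C\cap D$.
Let $s,t$ be holomorphic sections of a line bundle $E$ over $V$, with $D=\{s=0\}$.
Let $L\subset V\setminus D$ and $\Lambda\subset V\setminus C$ be compact sets such that
$$2|t|\leq|s|\ \text{ on }L,\qquad |t|\geq2|s|\ \text{ on }\Lambda.$$
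Then there are a Stein surface $W$ and a holomorphic map $\pi:W\to V\setminus\Lambda$ such that:
\begin{enumerate}
\item\label{m_bihol} $\pi$ maps $W\setminus\pi^{-1}(D)$ biholomorphically onto a neighbourhood of $L$.
\item\label{m_lift} There is a holomorphic map $j:C\to W$ with $\pi\circ j=\mathrm{id}_C$.
\item\label{m_fibre} For every $q\in C\cap D$ the fibre $\pi^{-1}(q)$ is a smooth curve in $W$.
\end{enumerate}
\end{LEM}

\begin{proof}
Let $E_C$ be the line bundle of the reduced divisor $C$ and let $f$ be its section with divisor $C$.
For an integer $m\geq2$ let $\pi$ be the projection of the bundle $E_C\otimes E^{-m}$, and let $T$ be the subset of its total space given by the equation
$$s(x)^m\,y=f(x),\qquad x\in V,\ \ y\in(E_C\otimes E^{-m})_x.$$
In local trivialisations the differential of $s^my-f$ equals $s^m\,dy+ms^{m-1}y\,ds-df$.
It is non-zero where $s\neq0$.
At a point of $T$ with $s(x)=0$ we have $x\in C\cap D$, and the differential equals $-df(x)\neq0$.
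So $T$ is a closed two-dimensional submanifold of a Stein manifold.
Over $V\setminus D$ it is the graph of $f/s^m$, over $D\setminus C$ it is empty, and over a point of $C\cap D$ it is the whole fibre.

Choose holomorphic sections $e_1,\ldots,e_l$ of $E_C^{-1}$, independent of $m$ and without a common zero on $\Lambda$.
The formula
$$g(x,y):=\big(e_1(x)t(x)^my,\ldots,e_l(x)t(x)^my\big)$$
defines a holomorphic map $T\to\CC^l$, so $W:=\{\|g\|<1\}$ is a Stein surface.
Over $V\setminus D$ we have $g=(t/s)^m(e_1f,\ldots,e_lf)$.
The map $(e_1f,\ldots,e_lf)$ is bounded on $L$ and bounded away from zero on $\Lambda$.
Hence for large $m$ we have $\|g\|<1$ over $L$ and $\|g\|>1$ over $\Lambda\setminus D$.
As $T$ has no points over $\Lambda\cap D$, we get $\pi(W)\cap\Lambda=\varnothing$ and \ref{m_bihol}.
In \ref{m_lift} take $j(x):=(x,0)$.
Finally, the fibre in \ref{m_fibre} is closed in $W$ and is a non-empty open subset of a complex line.
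\end{proof}

\section{A complete bounded manifold which is not Stein}\label{sect_main}

\begin{THE}\label{th_main}
For every $n\geq2$ there is a connected $n$-dimensional complex manifold $X$ with the following properties:
\begin{enumerate}
\item\label{t_union} $X$ is the union of Stein domains $X_0\Subset X_1\Subset X_2\Subset\ldots$
\item\label{t_imm} There is a complete injective holomorphic immersion $F:X\to\BB_{2n+11}$.
\item\label{t_discs} There are a compact set $K\subset X_0$ and analytic discs $\alpha_k:\CDD\to X$, $k\geq0$, such that $\alpha_k(\TT)\subset K$ and $\alpha_k(0)\notin X_k$.
\item\label{t_loops} Every loop in $X_0$ is null-homotopic in $X$.
\end{enumerate}
\end{THE}

By \ref{t_discs} and the maximum principle, the holomorphic hull of $K$ is not compact and $X$ has no plurisubharmonic exhaustion function.
In particular, $X$ is not Stein.
Property \ref{t_loops} will be needed in Section \ref{sect_simply}.
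We have not tried to minimise the dimension of the ball.

The domains $X_k$ are constructed inductively.
The following definition collects the data which are passed from one step to the next.

\begin{DEF}\label{def_conf}
A \textit{configuration} $(S,D,U,\beta,F)$ consists of a Stein surface $S$, a smooth curve $D\subset S$, an open set $U\Subset S\setminus D$, a proper holomorphic map $\beta:\Omega\to S$ of an open set $\Omega\subset\CC$ containing $\CDD$, and a holomorphic map $F=(G,H):S\to\BB_{15}\subset\CC^5\times\CC^{10}$, such that:
\begin{enumerate}[label=(c\arabic*)]
\item\label{c_boundary} $\beta(\TT)\subset U$.
\item\label{c_transversal} $\beta^{-1}(D)=\{0\}$ and $\beta$ is transversal to $D$ at $0$.
\item\label{c_immersion} $G$ is an injective immersion.
\end{enumerate}
\end{DEF}

\begin{PROP}\label{prop_step}
Let $(S,D,U,\beta,F)$ be a configuration, let $L\subset S\setminus D$ be a compact set containing $U$, and let $\theta\in(0,1)$.
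Then there are a configuration $(\wt S,\wt D,\wt U,\wt\beta,\wt F)$ and an injective holomorphic map $\iota$ from a neighbourhood of $L$ to $\wt S\setminus\wt D$, with $\wt U=\iota(U)$, such that:
\begin{enumerate}
\item\label{s_close} For all $x,y\in L$ we have
$$\|\wt F(\iota(x))-F(x)\|\leq\theta,\qquad \|\wt F(\iota(x))-\wt F(\iota(y))\|\geq(1-\theta)\|F(x)-F(y)\|.$$
\item\label{s_far} The points of $\wt S$ which can be joined to $\iota(L)$ by a path of $\wt F$-length at most $1$ form a compact subset of $\wt S\setminus\wt D$.
\item\label{s_disc} There is an analytic disc $\alpha:\CDD\to\wt S\setminus\wt D$ such that $\alpha(0)\notin\iota(L)$, $\alpha(\TT)\subset\wt U$, and $\alpha|_\TT$ is homotopic in $\wt U$ to $\iota\circ\beta|_\TT$.
\end{enumerate}
\end{PROP}

\noindent
In the proof we replace $\beta$ by two nearby discs.
One of them passes through a labyrinth and becomes $\wt\beta$; the other one passes beside it and becomes $\alpha$.

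\begin{proof}
\textit{Step 1: coordinates along $\beta$.}
Put $p:=\beta(0)$.
Choose a Stein open set $V\Subset S$ containing $L\cup\beta(\CDD)$, an open set $\Omega_0\Subset\Omega$ containing the compact set $\beta^{-1}(\overline V)$, and $R>2$ with $\overline{\Omega_0}\subset R\DD$.
Let $E$ be the line bundle of $D$ and let $s$ be its section with divisor $D$.
Take a holomorphic section $t$ of $E$ with $t(p)\neq0$.
After multiplying $t$ by a small constant we have $2|t|\leq|s|$ on $L$.

The sheaf of holomorphic vector fields tangent to $D$ is coherent, so there is such a field on $S$ which does not vanish at $p$.
Let $\phi(z,w)$ be the image of $\beta(z)$ under its flow at the complex time $w$.
For small $\delta\in(0,1)$ the map $\phi$ is holomorphic on the compact set $\Pi:=\overline{\Omega_0}\times\delta\CDD$.
The flow preserves $D$ and its complement, so by \ref{c_transversal}
\begin{equation}\label{eq_preimage}
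\phi^{-1}(D)=\{0\}\times\delta\CDD,
\end{equation}
and the derivative of $\phi$ at the origin is invertible.
Decreasing $\delta$, we may assume that:
\begin{enumerate}[label=(\alph*)]
\item\label{a_chart} $\phi$ maps a neighbourhood of $(\delta\CDD)^2$ biholomorphically onto a set on which $|t|>2|s|$; in particular this set misses $L$.
\item\label{a_out} $\phi(\partial\Omega_0\times\delta\CDD)\cap\overline V=\varnothing$.
\item\label{a_in} $(1+\delta)\CDD\subset\Omega_0$, and for $|w|\leq\delta$ we have $\phi(z,w)\in V$ if $|z|\leq1+\delta$, and $\phi(z,w)\in U$ if $1-\delta\leq|z|\leq1+\delta$.
\end{enumerate}
By \eqref{eq_preimage} and \ref{a_chart}, the compact set $\phi(\Pi\setminus(\delta\DD)^2)$ does not contain $p$.
Hence there is $\eps\in(0,\delta/3)$ such that
\begin{equation}\label{eq_unique}
\text{every point of $O:=\phi\big((3\eps\DD)^2\big)$ has exactly one preimage in $\Pi$.}
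\end{equation}
The map $G\circ\phi$ is an injective immersion near $\eps\CBB_2$.
By Lemma \ref{lem_lipschitz} there is $M>0$ such that every path in $\eps\CBB_2$ of length greater than $M$ has $(G\circ\phi)$-length greater than $1$.
Let $\Lambda$, $r$, $\gamma$, $\Gamma$ be given by Proposition \ref{prop_disc} for these $R$, $\eps$, $M$.
A path from $p$ to $L$ has to leave $\phi(\eps\CBB_2)$, so
\begin{equation}\label{eq_long}
\text{every path in $S\setminus\phi(\Lambda)$ from $p$ to $L$ has $G$-length greater than $1$.}
\end{equation}

\textit{Step 2: the two discs.}
Define
\begin{align*}
\Omega_1&:=\{\zeta\in r\DD:\gamma_1(\zeta)\in\Omega_0,\ \phi(\gamma(\zeta))\in V\}, & \beta_1&:=\phi\circ\gamma:\Omega_1\to V,\\
\Omega_2&:=\{z\in\Omega_0:\phi(z,2\eps)\in V\}, & \beta_2&:=\phi(\,\cdot\,,2\eps):\Omega_2\to V.
\end{align*}
The maximum principle gives $|\gamma_1|<1+\eps$ on $\CDD$.
So by \ref{a_in} we have $\CDD\subset\Omega_i$ and $\beta_i(\TT)\subset U$ for $i=1,2$.
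The loops $\phi(\,\cdot\,,w)|_\TT$, $0\leq w\leq2\eps$, form a homotopy in $U$ from $\beta|_\TT$ to $\beta_2|_\TT$.

Both maps $\beta_i:\Omega_i\to V$ are proper.
Indeed, let points $\zeta_\nu\in\Omega_1$ tend to $\zeta\in r\CDD$ and let $\beta_1(\zeta_\nu)$ converge in $V$.
Then $\gamma_1(\zeta)\in\overline{\Omega_0}\subset R\DD$, so $\zeta\notin r\TT$.
Moreover $\phi(\gamma(\zeta))\in V$, so $\gamma_1(\zeta)\notin\partial\Omega_0$ by \ref{a_out}.
Thus $\zeta\in\Omega_1$.
For $\beta_2$ it suffices to use \ref{a_out}.
Consequently
$$C:=\beta_1(\Omega_1)\cup\beta_2(\Omega_2)$$
is a curve in $V$.

By \eqref{eq_preimage} we have $C\cap D\subset O$.
By \eqref{eq_unique}, in the coordinates $(z,w)$ on $O$ the curve $C$ is the union of $\Gamma$ and the line $\{w=2\eps\}$.
These two sets are disjoint from each other and from $\Lambda$.
It follows that $C$ misses $\phi(\Lambda)$ and is smooth at the points of $C\cap D$, and that
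\begin{equation}\label{eq_point}
\beta_1^{-1}(p)=\{0\},\qquad\beta_1'(0)\neq0,\qquad p\notin\beta_2(\Omega_2).
\end{equation}

\textit{Step 3: the new surface.}
Apply Lemma \ref{lem_modification} in $V$ to the curves $C$, $D\cap V$ and the compact sets $L$, $\phi(\Lambda)$.
We obtain $\pi:W\to V\setminus\phi(\Lambda)$ and $j:C\to W$.
Let $\iota$ be the inverse of $\pi|_{W\setminus\pi^{-1}(D)}$; note that $\iota=j$ on $C\setminus D$.
Take a proper holomorphic map $h:W\to\CC^5$, multiplied by so small a constant that the Stein open set
$$\wt S:=h^{-1}(\DD^5)\Subset W$$
contains $\iota(L)$, $j(\beta_1(\CDD))$ and $j(\beta_2(\CDD))$.
Restrict $\iota$ to $\iota^{-1}(\wt S)$ and put
$$\wt D:=\wt S\cap\pi^{-1}(p),\qquad \wt U:=\iota(U),\qquad \alpha:=j\circ\beta_2|_{\CDD}.$$
Let $\wt\beta$ be the restriction of $j\circ\beta_1$ to the preimage of $\wt S$.

The set $\wt D$ is a smooth curve in $\wt S$, disjoint from the image of $\iota$.
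The map $j\circ\beta_1:\Omega_1\to W$ is proper, because its composition with $\pi$ is proper.
Hence $\wt\beta$ is a proper map to $\wt S$, and clearly $\wt\beta(\TT)\subset\wt U$.
By \eqref{eq_point} we have $\wt\beta^{-1}(\wt D)=\{0\}$.
The intersection is transversal, since $d\pi$ annihilates the tangent line of $\wt D$ but not the vector $\wt\beta'(0)$.
So \ref{c_boundary} and \ref{c_transversal} hold.
By \eqref{eq_point} again, $\alpha$ avoids $\wt D$.
The point $\pi(\alpha(0))=\phi(0,2\eps)$ lies in $D$, hence $\alpha(0)\notin\iota(L)$.
Together with the homotopy from Step 2, this gives \ref{s_disc}.

\textit{Step 4: the new map.}
Let $\eta>0$.
By Theorem \ref{th_embedding} there is an injective holomorphic immersion $\wt G:W\to\CC^5$ with $\|\wt G-G\circ\pi\|<\eta$ on the compact set $P:=h^{-1}(\CDD{}^5)$.
On $\wt S$ define
$$\wt H:=H\circ\pi+\eta\,(J\circ h_1,\ldots,J\circ h_5),\qquad \wt F:=(\wt G,\wt H).$$
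Then $\|\wt F-F\circ\pi\|<3\eta$ on $\wt S$.
As $F(\pi(P))$ is a compact subset of $\BB_{15}$, for small $\eta$ the map $\wt F$ takes values in $\BB_{15}$, and we have obtained a configuration.
Lemma \ref{lem_lipschitz}, applied to the injective immersion $F$ and the map $\wt F\circ\iota-F$, gives \ref{s_close} for small $\eta$.

The immersion $\wt F$ is complete.
To see this, let $\sigma:[0,1)\to\wt S$ have finite $\wt F$-length.
Then it has finite $\wt G$-length and finite $\wt H$-length.
By Lemma \ref{lem_lipschitz}, applied to $\wt G$ on $P$, it also has finite $(H\circ\pi)$-length.
So each of the paths $h_i\circ\sigma$ has finite $J$-length, and therefore stays in a compact subset of $\DD$.
Since $h$ is proper, $\sigma$ stays in a compact subset of $\wt S$.

Thus the set in \ref{s_far} is compact, and it remains to show that it misses $\wt D$.
The injective map $G$ is a homeomorphism of the compact set $\pi(P)\subset S\setminus\phi(\Lambda)$ onto $Q:=G(\pi(P))$.
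By \eqref{eq_long}, every path in $Q$ from $G(p)$ to $G(L)$ has length greater than $1$.
If $\sigma$ is a path in $\wt S$ from $\wt D$ to $\iota(L)$, then $\wt G\circ\sigma$ lies in the $\eta$-neighbourhood of $Q$ and joins the $\eta$-neighbourhoods of $G(p)$ and $G(L)$.
By Lemma \ref{lem_paths}, for small $\eta$ every such $\sigma$ has $\wt G$-length, and hence $\wt F$-length, greater than $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
First let $n=2$.
We start with the configuration
\begin{gather*}
S_0:=(3\DD)^2,\qquad D_0:=\{z=0\},\qquad U_0:=\{\tfrac23<|z|<\tfrac32,\ |w|<\tfrac12\},\\
\beta_0:3\DD\ni\zeta\mapsto(\zeta,0),\qquad F_0(z,w):=\tfrac15(z,w,0,\ldots,0),
\end{gather*}
and we put $X_0:=\{\frac12<|z|<2,\ |w|<1\}$ and $K:=\overline{U_0}$.

Suppose that we have a configuration $(S_k,D_k,U_k,\beta_k,F_k)$ and a Stein domain $X_k$ with $U_k\subset X_k\Subset S_k\setminus D_k$.
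Apply Proposition \ref{prop_step} with $L=\overline{X_k}$ and $\theta=2^{-k-2}$.
We get the next configuration, a map $\iota_k$ and a disc $\alpha_k$.
The union of $\alpha_k(\CDD)$ and the set described in Proposition \ref{prop_step}\ref{s_far} is a connected compact subset of the Stein surface $S_{k+1}\setminus D_{k+1}$.
Let $X_{k+1}\Subset S_{k+1}\setminus D_{k+1}$ be a Stein domain containing it.

Identify $\overline{X_k}$ with its image in $X_{k+1}$ under $\iota_k$, and let $X$ be the direct limit of the domains $X_k$.
It is a connected surface satisfying \ref{t_union}.
All the sets $U_k$ are identified with $U_0$, so the discs $\alpha_k$ satisfy \ref{t_discs}.
The fundamental group of $X_0$ is generated by $\beta_0|_\TT$.
This loop is homotopic to $\alpha_0|_\TT$, which bounds a disc in $X_1$.
This gives \ref{t_loops}.

By Proposition \ref{prop_step}\ref{s_close}, the maps $F_k$ converge locally uniformly on $X$ to a holomorphic map $F$ with $\|F\|\leq1$.
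Since $\prod_{k\geq0}(1-2^{-k-2})\geq\frac12$, we have
\begin{equation}\label{eq_lower}
\|F(x)-F(y)\|\geq\tfrac12\|F_k(x)-F_k(y)\|,\qquad x,y\in\overline{X_k},\ \ k\geq0.
\end{equation}
Hence $F$ is an injective immersion.
The function $\|F\|^2$ is then strictly plurisubharmonic and has no maximum, so $F(X)\subset\BB_{15}$.

Let $\sigma:[0,1)\to X$ be a path whose image is not relatively compact, and let $\sigma(0)\in X_m$.
For $k\geq m$ let $t_k$ be the first time at which $\sigma$ meets $\partial X_k$.
The path $\sigma|_{[t_k,t_{k+1}]}$ lies in $\overline{X_{k+1}}$ and joins $\overline{X_k}$ to a point outside $X_{k+1}$.
By the choice of $X_{k+1}$ its $F_{k+1}$-length is greater than $1$, so by \eqref{eq_lower} its $F$-length is at least $\frac12$.
Thus $\sigma$ has infinite $F$-length, and $F$ is complete.

For $n>2$ take $X\times\DD^{n-2}$, exhausted by the domains $X_k\times\big(\frac{k+1}{k+2}\DD\big)^{n-2}$, with the compact set $K\times\{0\}$, the discs $(\alpha_k,0)$ and the map
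$$(x,\zeta_1,\ldots,\zeta_{n-2})\mapsto\frac{1}{\sqrt{n-1}}\big(F(x),J(\zeta_1),\ldots,J(\zeta_{n-2})\big)\in\BB_{2n+11}.$$
All four properties carry over.
\end{proof}

\section{Curvature and hyperbolicity of $X$}\label{sect_curv}

The implication \ref{p_curv} $\Rightarrow$ \ref{p_kob} is a classical consequence of the Ahlfors--Schwarz lemma (see \cite{kobayashi}).
The consequences of \ref{p_imm} are also well known, and we recall the short arguments.
By the \textit{inner Carath\'eodory distance} we mean the integrated form of the Carath\'eodory--Reiffen metric; it does not exceed the Kobayashi distance (see \cite{jarnickipflug}, \cite{kobayashi}).

\begin{PROP}\label{prop_curv}
Let $X$ be a connected complex manifold with a complete holomorphic immersion $F:X\to\BB_N$.
Then:
\begin{enumerate}
\item\label{k_curv} $X$ has a complete K\"ahler metric with holomorphic bisectional curvature at most $-1$.
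\item\label{k_hyp} The inner Carath\'eodory and the Kobayashi pseudodistances of $X$ are distances, and their closed balls are compact.
\item\label{k_compact} $X$ contains no compact analytic set of positive dimension.
\end{enumerate}
\end{PROP}

\begin{proof}
Equip $\BB_N$ with the multiple of the Bergman metric whose holomorphic sectional curvature equals $-2$.
Its holomorphic bisectional curvature takes values in $[-2,-1]$.
By the Gauss equation, this curvature does not increase on passing to a complex submanifold.
The metric of $\BB_N$ dominates a positive multiple of the Euclidean one, so its pull-back by $F$ is complete.
This proves \ref{k_curv}.

The functions $\langle F,e\rangle$, $\|e\|=1$, map $X$ to $\DD$.
Hence the Carath\'eodory--Reiffen length of a tangent vector $v$ is at least $\|dF(v)\|$.
So both pseudodistances in \ref{k_hyp} dominate the complete Riemannian distance induced by $F$.
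As they are continuous, \ref{k_hyp} follows.

Finally, $F$ is constant on every connected compact analytic set, and it is locally injective.
This gives \ref{k_compact}.
\end{proof}

Applying this to the manifold of Theorem \ref{th_main}, we obtain:

\begin{CRL}\label{cor_union}
For every $n\geq2$ there is an increasing union of $n$-dimensional Stein domains which is not Stein and has all of the following properties: it is complete Kobayashi hyperbolic (hence taut), it is complete for the inner Carath\'eodory distance, its bounded holomorphic functions separate points and give local coordinates, and it carries a complete K\"ahler metric with holomorphic bisectional curvature at most $-1$.
\end{CRL}

\begin{RM}\label{rem_unbounded}
On a manifold which is not Stein, the metric from the proof of Proposition \ref{prop_curv} cannot have its curvature bounded from below as well.
Indeed, this metric has a global potential $u\geq0$, namely a multiple of $-\log(1-\|F\|^2)$.
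A complete Riemannian manifold of bounded curvature has a smooth exhaustion function $\rho$ with bounded Hessian (see \cite{shi}).
For large $c$ the function $\rho+cu$ would then be a strictly plurisubharmonic exhaustion.
\end{RM}

\section{The case of simply connected manifolds}\label{sect_simply}

A covering of a non-Stein manifold may well be Stein.
For the manifold $X$ this is prevented by property \ref{t_loops} of Theorem \ref{th_main}, together with the fact that analytic discs lift to coverings.

\begin{THE}\label{th_yau}
For every $n\geq2$ there is a complete simply connected $n$-dimensional K\"ahler manifold $Y$ such that:
\begin{enumerate}
\item\label{y_curv} The holomorphic bisectional curvature of $Y$ is at most $-1$.
\item\label{y_compact} $Y$ contains no compact analytic set of positive dimension.
\item\label{y_union} $Y$ is an increasing union of Stein domains and admits a complete holomorphic immersion into a ball.
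\item\label{y_stein} $Y$ is not holomorphically convex and has no plurisubharmonic exhaustion function.
In particular, $Y$ is not Stein.
\end{enumerate}
\end{THE}

\noindent
There is no such example for $n=1$, since every non-compact Riemann surface is Stein.

\begin{proof}
Let $X$, $X_k$, $F$, $K$, $\alpha_k$ be as in Theorem \ref{th_main}, and let $q:Y\to X$ be the universal covering.
A Riemannian covering of a complete manifold is complete, so $F\circ q$ is a complete holomorphic immersion into a ball.
Proposition \ref{prop_curv} gives the required K\"ahler metric, as well as \ref{y_curv} and \ref{y_compact}.

Fix $y_0\in q^{-1}(X_0)$ and let $Y_k$ be the component of $q^{-1}(X_k)$ containing $y_0$.
It is a covering of $X_k$, hence a Stein domain.
The projection of any compact path starting at $y_0$ lies in some $X_k$, so the domains $Y_k$ increase to $Y$.
This proves \ref{y_union}.

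Since every loop in $X_0$ is null-homotopic in $X$, there is a continuous map $\psi:X_0\to Y$ with $q\circ\psi=\mathrm{id}_{X_0}$.
Let $\wt\alpha_k:\CDD\to Y$ be the lift of $\alpha_k$ with $\wt\alpha_k(1)=\psi(\alpha_k(1))$.
On the connected set $\TT$ the maps $\wt\alpha_k$ and $\psi\circ\alpha_k$ are lifts of the same map and agree at one point, so they coincide.
Thus all the discs $\wt\alpha_k$ have their boundaries in the compact set $\psi(K)$.
Their centres leave every compact subset of $Y$, because $q(\wt\alpha_k(0))\notin X_k$.
Now \ref{y_stein} follows from the maximum principle.
\end{proof}

Our construction does not control the higher homotopy groups of $Y$, and by Remark \ref{rem_unbounded} it cannot give a two-sided bound for the curvature.
So we do not know the answer to the following question.

\begin{PROBLEM}
Let $Y$ be a complete simply connected K\"ahler manifold with negative holomorphic bisectional curvature and without compact analytic sets of positive dimension.
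Must $Y$ be Stein if it is contractible, or if this curvature lies between two negative constants?
\end{PROBLEM}

\end{document}
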